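\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\p}{\partial}
\newcommand{\ul}{\underline}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Complex quotient flows without subsolutions]{The parabolic flows for complex quotient equations without subsolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the flow for complex quotient equations on closed K\"ahler manifolds when no subsolution is given. For a constant right-hand side, we prove that the normalized flow always converges to a unique weak solution, which has at most logarithmic poles along a proper analytic set. For $k=n$ the convergence is smooth off this set. For a general right-hand side, we find the asymptotic speed and necessary and sufficient conditions for smooth convergence.
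\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,\omega)$ is a connected closed K\"ahler manifold of complex dimension $n$, and $1\le l<k\le n$. We denote by $\Gamma_k$ the cone of real $(1,1)$ forms whose $\omega$-eigenvalues lie in the $k$-th G\aa rding cone. Fix a smooth closed form $\chi\in\Gamma_k$ and a smooth function $\psi>0$. Write $dd^c=\frac{\sqrt{-1}}2\p\bar\p$, $\chi_u=\chi+dd^cu$, and $\cH=\{u\in C^\infty(M):\chi_u\in\Gamma_k\}$. We consider the flow
\begin{equation}\label{flow}
\frac{\p u}{\p t}=F(\chi_u):=\log\frac{\chi_u^k\wedge\omega^{n-k}}{\chi_u^l\wedge\omega^{n-l}}-\log\psi,\qquad u(\cdot,0)=u_0\in\cH .
\end{equation}
It is designed to find $u\in\cH$ and a constant $\beta$ with
\begin{equation}\label{elliptic}
\chi_u^k\wedge\omega^{n-k}=e^\beta\psi\,\chi_u^l\wedge\omega^{n-l}.
\end{equation}
If $\psi$ is constant, a smooth solution must have
$e^\beta\psi=c:=\int_M\chi^k\wedge\omega^{n-k}\big/\int_M\chi^l\wedge\omega^{n-l}$.
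We leave out $l=0$, where there is no obstruction and the flow always converges \cite{PT}. For $l\geq1$, the classical results \cite{SW,FLM,Sz} rest on the following notion.

\begin{definition}
A function $\ul u\in\cH$ is a \emph{$\mathcal C$-subsolution for $\psi$} if
$k\chi_{\ul u}^{k-1}\wedge\omega^{n-k}>l\psi\,\chi_{\ul u}^{l-1}\wedge\omega^{n-l}$.
\end{definition}

Sun \cite{Sun} proved that the flow from $u_0=0$ converges smoothly, after normalization, if there is a $\mathcal C$-subsolution for $\psi$ and $\psi\ge c$. Phong and T\^o \cite{PT} obtained a general theory of such flows. Consider the two numbers
\[
a=\sup_{w\in\cH}\min_MF(\chi_w),\qquad b=\inf_{w\in\cH}\max_MF(\chi_w).
\]
The number $e^b$ is essentially the sup-slope of Guo and Song \cite{GS}, who characterized the solvability of \eqref{elliptic} by subsolutions at this level. Numerical criteria for subsolutions are now known \cite{Chen,CNX,FLZZ1}.

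Much less is known when there is no subsolution. Fang and Lai \cite{FL} treated $k=n$ under Calabi symmetry, and Datar, Mete and Song \cite{DMS} predicted a canonical singular limit for the $J$-flow, where $(k,l)=(n,n-1)$. Murakami \cite{Mu} proved weak convergence for $k=n$ in the semistable case. Liu \cite{Liu} proved that the $J$-flow always converges, smoothly off an analytic set, and identified the limiting slope birationally. For general $k$, Fu, Li, Zhang and Zhang \cite{FLZZ2} solved the elliptic equation in semistable classes of positive polynomial mass. As far as we know, the unstable case without symmetry was open for every $(k,l)\ne(n,n-1)$.

The following definition extends the one used for the $J$-equation in \cite{Liu}.

\begin{definition}
A function $v\in L^1(M)$ is a \emph{weak subsolution at level $\beta$}, written $v\in\cS_\beta$, if the current $\chi_v$ has measure coefficients and its Lebesgue decomposition $\chi_v^{\ac}+\chi_v^{\mathrm s}$ has these properties: $\chi_v^{\ac}\in\Gamma_k$ and $F(\chi_v^{\ac})\ge\beta$ almost everywhere, and the density of $\chi_v^{\mathrm s}$ with respect to its total variation lies in $\ol\Gamma_k$.
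\end{definition}

Let $\langle w\rangle$ be the average of $w$ with respect to $\omega^n$, and let $\tilde w=w-\langle w\rangle$. Our main result has no subsolution or stability hypothesis.

\begin{theorem}\label{main}
Let $\psi$ be constant. For every $u_0\in\cH$ the flow \eqref{flow} exists for all time, and the following hold.
\begin{enumerate}
\item[(i)] There is exactly one $v\in\cS_b$ with $\langle v\rangle=0$. It satisfies
\[
(\chi_v^{\ac})^k\wedge\omega^{n-k}=e^b\psi\,(\chi_v^{\ac})^l\wedge\omega^{n-l}\quad\text{a.e.}
\]
\item[(ii)] As $t\to\infty$, $\tilde u\to v$ in $W^{1,p}(M)$ for $1\le p<\frac{2n}{2n-1}$, and $\chi_u\to\chi_v^{\ac}$ in measure.
\item[(iii)] There is a quasi-plurisubharmonic function $\phi$, independent of $u_0$, with analytic singularities along a proper (possibly empty) analytic set $Z$, such that $\phi-C\le\tilde u\le C$ for all $t$. Moreover $\p_tu\to b$ locally uniformly on $M\setminus Z$.
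\item[(iv)] If $k=n$, then $\tilde u\to v$ in $C^\infty_{\rm loc}(M\setminus Z)$.
\end{enumerate}
\end{theorem}

For variable $\psi$ we have the following.

\begin{theorem}\label{general}
For every $\psi$ and every $u_0\in\cH$, the flow \eqref{flow} exists for all time, and
\[
\min_M\p_tu\nearrow a,\qquad \max_M\p_tu\searrow b,\qquad \p_tu\to b\ \text{ a.e.}
\]
Moreover $b=\max\{\beta:\cS_\beta\neq\emptyset\}$, and every $L^1$ limit point of $\tilde u$ as $t\to\infty$ lies in $\cS_b$. The following are equivalent:
\begin{enumerate}
\item[(A)] $\tilde u$ converges in $C^\infty(M)$ for one, equivalently for every, $u_0$;
\item[(B)] equation \eqref{elliptic} has a solution in $\cH$;
\item[(C)] there is a $\mathcal C$-subsolution for $e^b\psi$;
\item[(D)] there is a $\mathcal C$-subsolution for $e^a\psi$.
\end{enumerate}
\end{theorem}

If $\psi\ge c$, integration gives $a\le0$, so the hypotheses of \cite{Sun} imply (D). The equivalence of (B) and (C) is due to \cite{GS}. Two things are not proved here: smoothness of $v$ off $Z$ when $k<n$, and uniqueness of the limit when $\psi$ is not constant and (A) fails.

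The proof starts from an upper bound for $\p_t^2u$, whose analogue for the $J$-flow was used by Liu \cite{Liu}. It shows that $u$ is almost a solution wherever it is not far above a weak subsolution $v$. On that region we pair $dd^c(v-u)$ with a closed positive form built from $u$ alone. The resulting energy estimate is linear in $v$, and it gives convergence and uniqueness together without regularizing $v$. To construct $\phi$, we add a small constant to the defining polynomial, an idea of G.~Chen \cite{Chen}. We then run an auxiliary flow on the product of $M$ with a torus, which makes the potential quasi-plurisubharmonic. Parts (iii) and (iv), and only these, use a regularization theorem from the preprint \cite{FLZZ2}.

\section{Preliminary}

We write $\dot u=\p_tu$ and $m=k-l$. Let $S_j(A)$ be the $j$-th elementary symmetric function of the eigenvalues of $A$, so that $S_0=1$ and $S_j(A)\omega^n=C_n^jA^j\wedge\omega^{n-j}$. With $G_0=(S_k/S_l)^{1/m}$ and $\Psi=C_n^k\psi/C_n^l$, we have $F=m\log G_0-\log\Psi$. On $\Gamma_k$, the Newton--Maclaurin inequalities and $S_2>0$ give
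\begin{equation}\label{NM}
G_0^{k-j}S_j\le CS_k\quad(0\le j\le l),\qquad G_0^l\le CS_l,\qquad |A|\le S_1(A).
\end{equation}
By G\aa rding's inequality, $DS_l(A)\cdot B\ge0$ for $A\in\Gamma_k$ and $B\in\ol\Gamma_k$. By Euler's identity, $DS_l(A)\cdot A=lS_l(A)$. Since $S_1(\chi_w)>0$, Green's formula gives
\begin{equation}\label{green}
\max_M\tilde w\le C,\qquad \|\tilde w\|_{W^{1,p}}\le C_p\quad\Big(p<\frac{2n}{2n-1}\Big)
\end{equation}
for all $w\in\cH$. The same bounds hold for weak subsolutions.

Call a function $G>0$ on $\Gamma_k$ \emph{regular} if it is a smooth symmetric function of the eigenvalues, is concave and homogeneous of degree one, has $\p G/\p\lambda_i>0$, and tends to $0$ at $\p\Gamma_k$. It is classical that $G_0$ is regular. For any regular $G$ we put $F=m\log G-\log\Psi$ and define the flow, $a$, $b$ and $\cS_\beta$ as before. Then $DF\cdot B\ge0$ for $B\in\ol\Gamma_k$, and for all $B$
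\begin{equation}\label{concave}
D^2F(B,B)\le-\frac1m(DF\cdot B)^2 .
\end{equation}
Along the flow we write $Lf=DF(\chi_u)\cdot dd^cf$ and $\cF=DF(\chi_u)\cdot\omega$.

We need a perturbation of $G_0$. Its concavity is a case of the results of Lin \cite{Lin} and Fang--Ma recalled in \cite[\S2.1]{FLZZ2}; we give a direct proof.

\begin{lemma}\label{gauge}
Fix $0\le j<l$ and put $P_s=S_k-s^mS_l+\eps s^{k-j}S_j$. For small $\eps>0$, the smallest positive root $s=G_\eps(A)$ of $P_s(A)=0$ is a regular, real analytic function on $\Gamma_k$, and $G_0<G_\eps\le(1+C\eps)G_0$.
\end{lemma}

\begin{proof}
Let $\theta(x)$ be the root near $1$ of $1-\theta^m+x\theta^{k-j}=0$, for small $x\ge0$. Then
\begin{equation}\label{formula}
G_\eps=G_0\,\theta(\eps\xi),\qquad \xi=G_0^{k-j}S_j/S_k,
\end{equation}
and $0<\xi\le C$ by \eqref{NM}. This gives analyticity, homogeneity, the bounds and the boundary behavior.

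The set $\mathcal D=\{A\in\Gamma_k:S_l<2S_k\}$ is convex, and for small $\eps$
\[
\{G_\eps\ge1\}=\{A\in\mathcal D:h(A)\le1\},\qquad h=(S_l-\eps S_j)/S_k .
\]
So concavity of $G_\eps$ follows if $h$ is convex on $\mathcal D$. Fix $A\in\mathcal D$ and a direction $B$. The Helton--Vinnikov theorem \cite{HV,LPR} states that a form of degree $k$ in $(x,y,z)$, hyperbolic with respect to $(1,0,0)$ and equal to $1$ there, is $\det(xI+yQ+zE)$ for real symmetric $k\times k$ matrices $Q,E$. Apply it to $S_k(xA+yB+z\omega)/S_k(A)$. Since $\omega\in\Gamma_k$, we may take $E=\operatorname{diag}(e_i)$ with $e_i>0$. Comparing the coefficients of $z^d$ at $x=1$,
\[
C_{n-k+d}^d\,\frac{S_{k-d}}{S_k}(A+yB)=\sum_{|I|=d}\Big(\prod_{i\in I}e_i\Big)\mu_I(y),\qquad
\mu_I=\frac{\det(1+yQ_{I^c})}{\det(1+yQ)},
\]
where $Q_{I^c}$ is the principal submatrix complementary to $I$. If $Q_i$ is the $i$-th row of $Q$, then
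\[
\mu_I''(0)=\Big(\sum_{i\in I}Q_{ii}\Big)^2+\operatorname{tr}Q^2-\operatorname{tr}Q_{I^c}^2
\]
lies between $\sum_{i\in I}|Q_i|^2$ and $(d+2)\sum_{i\in I}|Q_i|^2$. Hence, with $d=k-j>m$,
\[
D^2h(B,B)\ge\sum_ie_i|Q_i|^2\big(C^{-1}S_{m-1;i}(e)-C\eps S_{d-1;i}(e)\big),
\]
where the index $i$ means that $e_i$ is omitted. On $\mathcal D$ we have $S_m(e)\le C$, so the $m$-th largest $e_i$ is bounded. Thus $S_{d-1;i}(e)\le CS_{m-1;i}(e)$, and $h$ is convex for small $\eps$.

Concavity and positivity give $\p G_\eps/\p\lambda_i\ge0$. If equality held at a point, $G_\eps$ would be constant on a ray in the $i$-th direction. By analyticity it would be constant on that line up to $\p\Gamma_k$, which is impossible.
\end{proof}

For $G=G_\eps$ with $\eps\ge0$, the function $F$ is strictly concave. Indeed, if $F$ is affine on a segment, then $G$ is constant there by \eqref{concave}. By analyticity the line through the segment never reaches $\p\Gamma_k$, whereas $\Gamma_k$ contains no line by \eqref{NM}.

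Unless stated otherwise, we take $j=0$. For a constant $s>0$, consider the closed form
\[
\Theta_s=kC_n^k\,\chi_u^{k-1}\wedge\omega^{n-k}-s^m\,lC_n^l\,\chi_u^{l-1}\wedge\omega^{n-l}.
\]
Differentiating $P_{G(A)}(A)=0$ at $A=\chi_u$, with $G=G_\eps$, gives
\begin{equation}\label{theta}
\Theta_s\wedge B=\big[W\,DF\cdot B+(G^m-s^m)DS_l\cdot B\big]\omega^n,\qquad W=S_k-\frac lm\eps G^k .
\end{equation}
For small $\eps\ge0$, \eqref{NM} gives $S_k/2\le W\le S_k$ and
\begin{equation}\label{Ps}
\p_sP_s\le-C^{-1}s^{k-1}\qquad(0<s\le G).
\end{equation}

We use the following consequence of \cite[Theorems 1 and 2]{PT}.

\begin{theorem}[Phong--T\^o]\label{PT}
For every regular $G$ and every $u_0\in\cH$, the flow has a smooth solution for all time. If $G=G_0$, there is a $\mathcal C$-subsolution $\ul u$ for $e^\beta\psi$, and $\max F(\chi_{u_0})\le\beta$, then $\tilde u$ converges in $C^\infty$.
\end{theorem}

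In \cite{PT}, long time existence is proved whenever there is a parabolic $\mathcal C$-subsolution, and convergence if its time derivative is at least $\max F(\chi_{u_0})$. For the first statement take $u_0-\Lambda t$ with $\Lambda$ large. This is a strict subsolution in the classical sense, and its difference from $u$ is bounded on finite time intervals. For the second statement take $\ul u+\beta t$.

\begin{lemma}\label{weak}
Let $G$ be regular.
\begin{enumerate}
\item[(i)] If $w_i\in\cH$, and $w_i\to v$ and $F(\chi_{w_i})\to\beta$ in $L^1$, then $v\in\cS_\beta$.
\item[(ii)] If $v\in\cS_\beta$, then $u(\cdot,t)\ge v+\beta t-C$ a.e., with $C$ independent of $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{NM} the forms $\chi_{w_i}$ have bounded mass, so $\chi_v$ has measure coefficients. For each smooth form $A\in\Gamma_k$, concavity gives $F(A)+DF(A)\cdot(\chi_{w_i}-A)\ge F(\chi_{w_i})$. In the limit,
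\[
F(A)+DF(A)\cdot(\chi_v-A)\ge\beta
\]
as measures. Separate the absolutely continuous and singular parts, and use a countable family of forms $A$ that is dense in every fiber. Extended by $-\infty$ outside $\Gamma_k$, the function $F$ is the infimum of its tangent planes. Hence $F(\chi_v^{\ac})\ge\beta$ a.e. The singular density $B$ satisfies $DF(A)\cdot B\ge0$ for all $A$. So $F(\omega+\tau B)\ge F(\omega)$ for all $\tau>0$, and $B\in\ol\Gamma_k$.

(ii) Concavity gives $L(v-u)\ge\beta-\dot u$. Thus $f=v+\beta t-u$ satisfies $(\p_t-L)f\le0$ in the sense of distributions. Pair this with nonnegative solutions of the backward adjoint equation, whose total mass is constant. We obtain $f\le\operatorname{ess\,sup}(v-u_0)<\infty$.
\end{proof}

\section{The time derivative estimate}

In this section $G$ is any regular function and $\Psi$ is arbitrary.

\begin{theorem}\label{speed}
We have $\min\dot u\nearrow a$, $\max\dot u\searrow b$ and $b=\max\{\beta:\cS_\beta\ne\emptyset\}$. For each $v\in\cS_b$ there is a function $h(t)=o(t)$ such that, almost everywhere on $M$,
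\begin{equation}\label{lower}
\dot u\ge b-m\tau-\frac{\tilde u-v+h(t)}{\tau t}\qquad\text{for all }t>0,\ 0<\tau\le1 .
\end{equation}
In particular $\dot u\to b$ a.e., and every $L^1$ limit point of $\tilde u$ lies in $\cS_b$.
\end{theorem}

\begin{proof}
Since $(\p_t-L)\dot u=0$, the function $\min\dot u$ increases to a limit $a^*$ and $\max\dot u$ decreases to a limit $b^*$. By definition, $a^*\le a$ and $b^*\ge b$. Differentiating again and using \eqref{concave} gives $(\p_t-L)\ddot u\le-\ddot u^2/m$. Therefore
\begin{equation}\label{semi}
\ddot u\le m/t .
\end{equation}

For $T>0$, let $\alpha_T$ and $\beta_T$ be the minimum and maximum of $(u(T)-u_0)/T$. The maximum principle gives $\alpha_TT\le u(t+T)-u(t)\le\beta_TT$ for all $t\geq0$. Combined with \eqref{semi}, this yields
\[
\dot u(t+T)\le\beta_T+mT/t,\qquad \dot u(t)\ge\alpha_T-mT/t .
\]
So $b^*\le\beta_T$ and $a^*\ge\alpha_T$ for every $T$. For $w\in\cH$, compare $u$ with $w+t\max F(\chi_w)$ and with $w+t\min F(\chi_w)$. This gives $\limsup\beta_T\le b$ and $\liminf\alpha_T\ge a$. Hence $a^*=a$ and $b^*=b=\lim\beta_T$. By \eqref{green},
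\begin{equation}\label{mean}
\langle u\rangle=bt+o(t).
\end{equation}

Since $\dot u\le b+o(1)$, \eqref{mean} provides times $t_i\to\infty$ with $\langle\dot u(t_i)\rangle\to b$, and then $\dot u(t_i)\to b$ in $L^1$. By \eqref{green} and Lemma \ref{weak}(i), a subsequence of $\tilde u(t_i)$ converges to an element of $\cS_b$. By \eqref{mean} and Lemma \ref{weak}(ii), $\cS_\beta$ is empty for $\beta>b$.

Finally, for $v\in\cS_b$, Lemma \ref{weak}(ii) and \eqref{semi} give
\[
v+b(1+\tau)t-C\le u\big((1+\tau)t\big)\le u(t)+\tau t\,\dot u(t)+m\tau^2t .
\]
This is \eqref{lower} with $h=\langle u\rangle-bt+C$. Letting $t\to\infty$ and then $\tau\to0$ shows that $\dot u\to b$ a.e. As $\dot u$ is bounded, the convergence holds in $L^1$, and Lemma \ref{weak}(i) gives the last assertion.
\end{proof}

\section{The energy estimate}

In this section and the next two, $\psi$ is constant. Changing this constant only adds a multiple of $t$ to $u$, so we assume $\Psi=1$.

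\begin{theorem}\label{energy}
Let $G=G_\eps$ with $\eps\ge0$ small, and let $v\in\cS_b$. Then $F(\chi_v^{\ac})=b$ a.e. Moreover $\tilde u\to\tilde v$ in $W^{1,p}$ for $p<\frac{2n}{2n-1}$, and $\chi_u\to\chi_v^{\ac}$ in measure.
\end{theorem}

\begin{proof}
Put $w=v-\tilde u$, $A=\chi_u$ and $B=\chi_v^{\ac}$, and fix $R>1$. By Theorem \ref{speed} there is a positive function $\delta=\delta(t)\to0$ such that
\begin{equation}\label{delta}
G^m\le e^b+\delta\ \text{ on }M,\qquad G^m\ge e^b-\delta\ \text{ a.e. on }\{w\ge-R-1\},
\end{equation}
where $G=G(A)$. Fix a large $t$ and define $s$ by $s^m=e^b-2\delta$. Let $\Theta=\Theta_s$ and $\Omega=\{G>s\}$.

By \eqref{theta}, on $\Omega$ we have $\Theta>0$ and $\Theta\wedge\chi_v^{\mathrm s}\ge0$. Put
\[
\mathcal B=F(A)+DF(A)\cdot(B-A)-F(B)\ge0 .
\]
On $\Omega$ we have $0<G^m-s^m\le3\delta$, $F(A)\le b+C\delta$ and $DS_l(A)\cdot(B-A)\ge-lS_l(A)$. So \eqref{theta} gives, as measures on $\Omega$,
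\begin{equation}\label{linear}
\Theta\wedge dd^cw\ge g\,\omega^n,\qquad g=W\big(\mathcal B+F(B)-b\big)-C\delta\,(S_k+S_l)(A).
\end{equation}

Choose a smooth convex function $\rho$ with $\rho=0$ on $(-\infty,-R-1]$, $0\le\rho'\le1$, and $\rho',\rho''>0$ on $[-R,R]$. On $\Omega$,
\begin{equation}\label{kato}
\Theta\wedge dd^c\rho(w)\ge\rho'(w)\,g\,\omega^n+\rho''(w)\,dw\wedge d^cw\wedge\Theta .
\end{equation}
To see this, mollify $w\in W^{1,1}$ in coordinates. Since $\Theta$ is smooth and $dd^cw$ has measure coefficients, mollification commutes with wedging by $\Theta$ up to an error that tends to $0$ in $L^1_{\rm loc}$. Apply the chain rule and pass to the limit, using Fatou's lemma for the last term.

By \eqref{delta}, $w<-R-1$ a.e. on the open neighborhood $\{G^m<e^b-\delta\}$ of $M\setminus\Omega$. Thus $\rho(w)$ has compact support in $\Omega$. Since $\Theta$ is closed, the left side of \eqref{kato} has total mass zero. The integrals of $S_k(A)$ and $S_l(A)$ are cohomological constants. Therefore
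\begin{equation}\label{main-energy}
\int_M\rho'(w)\,W\big(\mathcal B+F(B)-b\big)\omega^n+\int_M\rho''(w)\,dw\wedge d^cw\wedge\Theta\le C\delta .
\end{equation}

Let $U_R=\{|w|\le R,\ S_1(A)\le R\}$. Its complement has measure at most $C/R$. Since $F(A)=\dot u$ is bounded, on $U_R$ the form $A$ stays in a compact subset of $\Gamma_k$ that is independent of $t$. Hence $W\ge c_R$ and $\Theta\ge c_R\,\omega^{n-1}$ a.e. on $U_R$, for some $c_R>0$. Now \eqref{main-energy} gives
\[
\int_{U_R}\big(|\nabla w|^2+\mathcal B+F(B)-b\big)\omega^n\to0\qquad(t\to\infty).
\]
As $R$ is arbitrary, $F(B)=b$ a.e., and $\nabla w$ and $\mathcal B$ tend to $0$ in measure. By \eqref{green}, $\nabla w\to0$ in $L^p$ for every $p<\frac{2n}{2n-1}$. The Poincar\'e inequality then gives $\tilde u\to\tilde v$ in $W^{1,p}$. Finally, on $U_R\cap\{|B|\le R\}$ both $A$ and $B$ lie in a compact subset of $\Gamma_k$. By strict concavity of $F$, it follows that $A\to B$ in measure.
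\end{proof}

\section{The $L^\infty$ estimate}

Fix a small $\eps>0$. From now on $F$ and $b$ refer to $G_0$, while $F_\eps$ and $b_\eps$ refer to $G_\eps$. We first observe that
\begin{equation}\label{strict}
b_\eps>b .
\end{equation}
Indeed, a weak subsolution $v$ of $F$ at level $b$ is also one of $F_\eps$, so $b_\eps\ge b$. If equality held, Theorem \ref{energy} would give $F_\eps(\chi_v^{\ac})=b$ a.e. This contradicts $F_\eps>F$.

Choose $e^{b/m}<s_1<s_2<e^{b_\eps/m}$ and a smooth function $\kappa\ge0$ supported in $(s_1,s_2)$ with $\int\kappa=1$. For $w\in\cH$ define
\[
\mathcal E(w)=\int_M\Big(\int_0^{G_\eps(\chi_w)}\kappa(s)P_s(\chi_w)\,ds\Big)\omega^n .
\]

\begin{lemma}\label{morse}
There is a constant $c_0>0$ such that $\mathcal E(w)\ge c_0$ for all $w\in\cH$.
\end{lemma}

\begin{proof}
Let $u$ be the flow of $F_\eps$ starting at $w$, and let $G=G_\eps(\chi_u)$. We have $P_G=0$ and $\dot u=m\log G$, and each $\Theta_s$ is closed. Hence
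\[
\frac d{dt}\mathcal E(u)=\int_M\Big(\int_0^G\kappa(s)\Theta_s\,ds\Big)\wedge dd^c\dot u
=-m\int_M\frac{\kappa(G)}G\,dG\wedge d^cG\wedge\Theta_G\le0,
\]
since $\Theta_G>0$ by \eqref{theta}. By \eqref{Ps}, $P_s\ge C^{-1}s_1^{k-1}(G-s)$ for $s_1\le s\le G$. By Theorem \ref{speed}, $G\to e^{b_\eps/m}>s_2$ a.e. Fatou's lemma now bounds $\liminf\mathcal E(u)$ below by a positive constant independent of $w$.
\end{proof}

Weak subsolutions need not be quasi-plurisubharmonic when $k<n$. The next lemma deals with this.

\begin{lemma}\label{qpsh}
There is a quasi-plurisubharmonic function $f$ with $\chi_f^{\ac}\in\Gamma_k$ and $G_\eps(\chi_f^{\ac})\ge s_1$ a.e.
\end{lemma}

\begin{proof}
For $k=n$ this is Theorem \ref{speed} applied to $F_\eps$. Otherwise let $(Y,\omega_Y)$ be a flat complex torus of dimension $r=n-k$. On $M\times Y$ take the metric $\omega+\omega_Y$ and the form $\chi'=\chi+N\omega_Y$. For large $N$ we have $\chi'\in\Gamma_{k+r}$. Let $G'$ be the function of Lemma \ref{gauge} in dimension $n+r$ with indices $(k+r,l+r,j=r)$. We may assume that $\eps$ was chosen small enough for it too.

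For a function on $M$, the eigenvalues on the product are $(\lambda,N^{(r)})$, where $N^{(i)}$ denotes $i$ copies of $N$. Put
\[
S_d^N(\lambda)=N^{-r}S_{d+r}(\lambda,N^{(r)})=\sum_{i=0}^rC_r^iN^{-i}S_{d+i}(\lambda).
\]
If $(\lambda,N^{(r)})\in\Gamma_{k+r}$, then
\begin{equation}\label{facts}
\lambda\in\Gamma_k,\qquad \lambda_i>-rN,\qquad S_d^N\ge S_d\ \ (d<k),\qquad G'(\lambda,N^{(r)})\le G_\eps(\lambda).
\end{equation}
Indeed, deleting an entry of a vector in $\Gamma_q$ gives a vector in $\Gamma_{q-1}$. So $(\lambda,N^{(i)})\in\Gamma_{k+i}$ for $0\le i\le r$, and $(\lambda_i,N^{(r)})\in\Gamma_1$. This proves the first two claims. The third follows by iterating
\[
S_{d+i+1}(\lambda,N^{(i+1)})=NS_{d+i}(\lambda,N^{(i)})+S_{d+i+1}(\lambda,N^{(i)}),
\]
whose last term is positive for $d<k$. For the fourth, $G'(\lambda,N^{(r)})$ increases with $N$, and it tends to $G_\eps(\lambda)$ by \eqref{formula}.

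Run the flow of $m\log G'$ on $M\times Y$ from $0$, and let $b_N$ be its number $b$. By uniqueness, the solution is independent of the point of $Y$. We claim that $b_N\ge m\log s_1$ for large $N$.

If not, Theorem \ref{speed} shows that the solution $w$ at a large time satisfies $g:=G'(\chi'_w)\le s_1$ everywhere. By \eqref{facts}, $w\in\cH$ and $g\le G_\eps(\chi_w)$. By \eqref{Ps},
\[
\mathcal E(w)\le\int_MP_g(\chi_w)\,\omega^n .
\]
The definition of $g$ reads $S_k^N-g^mS_l^N+\eps g^kS_0^N=0$. Subtracting this from $P_g$ and using \eqref{facts},
\[
P_g(\chi_w)\le(S_k-S_k^N)+s_1^m(S_l^N-S_l).
\]
The integral of the right side is cohomological and is $O(1/N)$. For large $N$ this contradicts Lemma \ref{morse}, and the claim follows.

Let $f$ be an $L^1$ limit point of the normalized flow on $M\times Y$. It is a function on $M$ and a weak subsolution at level $b_N$. By \eqref{facts}, $\chi_f\ge-rN\omega$ and $G_\eps(\chi_f^{\ac})\ge s_1$ a.e.
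\end{proof}

We now use the following form of Demailly's regularization \cite[Proposition 2.8]{FLZZ2}, which extends a result of Liu \cite{Liu}.

\begin{theorem}[Fu--Li--Zhang--Zhang]\label{reg}
Let $\mathcal K$ be a closed convex set of real $(1,1)$ forms, defined by a condition on the $\omega$-eigenvalues and stable under adding semipositive forms. Let $f$ be quasi-plurisubharmonic with $\chi_f^{\ac}\in\mathcal K$ a.e. For each $\eta'>0$ there is a quasi-plurisubharmonic function $f'$ with analytic singularities, smooth off the proper analytic set $Z=\{f'=-\infty\}$, such that $\chi_{f'}+\eta'\omega\in\mathcal K$ on $M\setminus Z$.
\end{theorem}

Apply it to Lemma \ref{qpsh} with $\mathcal K=\{G_\eps\ge s_1\}$. Choose $\tau>0$ so small that $b_1:=m\log((1-\tau)s_1)>b$. Then choose $\eta,\eta'>0$ so small that $\tau\chi-((1-\tau)\eta'+\eta)\omega\in\Gamma_k$. Set $\phi=(1-\tau)f'$. Since $G_\eps$ is superadditive,
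\begin{equation}\label{barrier}
B:=\chi_\phi-\eta\omega\in\Gamma_k,\qquad F_\eps(B)\ge b_1\qquad\text{on }M\setminus Z .
\end{equation}

We return to the flow \eqref{flow}. Since $\dot u$ is bounded, \eqref{NM} gives
\begin{equation}\label{SkS1}
C^{-1}\le S_k(\chi_u),\qquad |\chi_u|\le S_1(\chi_u)\le CS_k(\chi_u).
\end{equation}

\begin{lemma}\label{key}
On $M\setminus Z$ we have $DF(\chi_u)\cdot(B-\chi_u)\ge b_1-\dot u-C/S_k(\chi_u)$.
\end{lemma}

\begin{proof}
Evaluate all functions at $A=\chi_u$. Apply \eqref{theta} to both $G_0$ and $G_\eps$, with $s=G_0(A)$. Using concavity of $F_\eps$ and \eqref{barrier},
\begin{align*}
S_k\,DF\cdot(B-A)&=W\,DF_\eps\cdot(B-A)+(G_\eps^m-G_0^m)\,DS_l\cdot(B-A)\\
&\ge W(b_1-F_\eps)-l\,(G_\eps^m-G_0^m)S_l .
\end{align*}
Here $(G_\eps^m-G_0^m)S_l=\eps G_\eps^k$, $W-S_k$ and $F_\eps$ are all bounded. Also $F_\eps-F=\log(1+\eps G_\eps^k/S_k)\le C/S_k$. Dividing by $S_k$ proves the lemma.
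\end{proof}

Put $b'=(b+b_1)/2$. By Theorem \ref{speed}, we can fix $t_0$ with $\dot u\le b'$ for $t\ge t_0$.

\begin{theorem}\label{C0}
There is a constant $C$ such that $\phi-C\le\tilde u\le C$ for all $t\ge0$.
\end{theorem}

\begin{proof}
The upper bound is \eqref{green}. For the lower bound we may fix $t\ge t_0$, and we follow the method of B\l ocki and Sz\'ekelyhidi \cite{Sz}. The function $\tilde u-\phi$ attains its minimum at some $x_0\notin Z$. Take a unit coordinate ball of uniform geometry centered at $x_0$, and a uniform $\eta_0>0$ with $\eta_0\,dd^c|z|^2\le\eta\omega$. Let $f=\tilde u-\phi+\eta_0|z|^2$.

For each real linear function $p$ with $|\nabla p|<\eta_0/2$, the function $f-p$ attains its minimum at an interior point outside $Z$. Let $\mathcal P$ be the set of these points. On $\mathcal P$ we have $D^2f\ge0$ and $f\le f(0)+\eta_0$. The area formula gives $\int_{\mathcal P}\det D^2f\ge C^{-1}$.

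On $\mathcal P$ we have $0\le dd^cf\le\chi_u-B$. So Lemma \ref{key} gives $b_1-b'\le C/S_k$, and $S_1(\chi_u)\le C$ by \eqref{SkS1}. As $S_1(B)>0$, the trace of $D^2f$ is bounded on $\mathcal P$, and so is its determinant. Thus $\mathcal P$ has measure at least $C^{-1}$. Since $\|\tilde u-\phi\|_{L^1}\le C$, we conclude that $f(0)\ge-C$.
\end{proof}

\section{The second order estimate}

\begin{theorem}\label{C2}
If $k=n$, there are constants $C,\Lambda$ such that $S_1(\chi_u)\le Ce^{-\Lambda\phi}$ for all $t\ge0$.
\end{theorem}

\begin{proof}
The computation follows \cite{SW,FLM}. Write $X=\chi_u$, and use normal coordinates in which $X$ is diagonal with eigenvalues $\lambda_i$. Let $F_i=\p F/\p\lambda_i$. Since $F=-\log S_m(\lambda^{-1})$, it is a symmetric concave function of $(\log\lambda_1,\dots,\log\lambda_n)$. Consequently
\[
-\sum_{i,j}F_{ij}\zeta_i\bar\zeta_j\ge\sum_i\frac{F_i}{\lambda_i}|\zeta_i|^2,\qquad
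\frac{F_i-F_j}{\lambda_j-\lambda_i}\ge\frac{F_i}{\lambda_j}\quad(i\ne j),
\]
where the quotient is understood as a limit if $\lambda_i=\lambda_j$. As $X$ is closed, $X_{i\bar jj}=X_{j\bar ji}$. The formula for the second derivative of a function of eigenvalues and the Cauchy--Schwarz inequality give
\[
-\sum_pD^2F(\nabla_pX,\nabla_{\bar p}X)\ge\sum_{i,j,p}\frac{F_i}{\lambda_j}|X_{i\bar jp}|^2
\ge\sum_{i,j}\frac{F_i}{\lambda_j}|X_{j\bar ji}|^2\ge\sum_iF_i\frac{|\p_iS_1|^2}{S_1}.
\]
Differentiate the flow twice and use $|X_{i\bar ip\bar p}-X_{p\bar pi\bar i}|\le CS_1$. We obtain
\[
(\p_t-L)\log S_1\le C_1\cF .
\]
For $t\ge t_0$, Lemma \ref{key} and $\langle\dot u\rangle\le b'$ give
\[
(\p_t-L)(\tilde u-\phi)\ge\eta\cF+b_1-b'-C/S_k .
\]

Let $H=\log S_1-\Lambda(\tilde u-\phi)$ with $\Lambda=C_1/\eta$. It tends to $-\infty$ along $Z$. If its maximum on $(M\setminus Z)\times[t_0,T]$ occurs at a time $t>t_0$, then $b_1-b'\le C/S_k$ at that point. There $S_1\le C$ by \eqref{SkS1}, and $H\le C$ by Theorem \ref{C0}. For $t\le t_0$ the bound $H\le C$ is clear. Since $\tilde u\le C$, the theorem follows.
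\end{proof}

\section{Convergence}

\begin{proof}[Proof of Theorem \ref{main}]
Long time existence is Theorem \ref{PT}, and $\cS_b\neq\emptyset$ by Theorem \ref{speed}. Theorem \ref{energy}, with $\eps=0$, shows that every normalized flow converges to every normalized element of $\cS_b$. This proves (i) and (ii).

The bounds in (iii) are Theorem \ref{C0}. They give $v\ge\phi-C$ a.e. Inserting this in \eqref{lower} and using the continuity of $\dot u$, we find that $\dot u\to b$ locally uniformly on $M\setminus Z$.

If $k=n$, Theorems \ref{C0} and \ref{C2} bound $\tilde u$ and $\chi_u$ on compact subsets of $M\setminus Z$. There the flow is uniformly parabolic. The Evans--Krylov estimate in the form of \cite{Chu} and the Schauder estimates give local bounds of all orders, uniform in $t$. Together with (ii), they prove (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
By Theorems \ref{PT} and \ref{speed}, only the equivalences remain. Note that $a\le b$. A solution of \eqref{elliptic} gives $b\le\beta\le a$, so in that case $a=b=\beta$.

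Suppose (C) holds. The same function is a $\mathcal C$-subsolution for $e^{b+\delta}\psi$ when $\delta>0$ is small. For any $u_0$, we have $\max\dot u\le b+\delta$ at some later time. Theorem \ref{PT}, applied from that time, gives (A) for every $u_0$.

If (A) holds for one $u_0$, the limit lies in $\cH$ because $\dot u$ is bounded. It solves \eqref{elliptic} because $\dot u\to b$ a.e. This is (B). A solution is a $\mathcal C$-subsolution for $e^b\psi$ by \eqref{theta}, so (B) implies (C). Since $a\le b$, (C) implies (D).

Finally suppose (D) holds with the function $\ul u$. We use a two-step path, as in \cite{Sun16}. Regard $a$ and $b$ as functions of $\psi$; they are continuous in the uniform norm and nonincreasing. Put
\[
\psi_0=\frac{\chi_{\ul u}^k\wedge\omega^{n-k}}{\chi_{\ul u}^l\wedge\omega^{n-l}},\qquad \psi_2=e^a\psi .
\]
Then $a(\psi_0)=b(\psi_0)=a(\psi_2)=0$, and $\ul u$ is a $\mathcal C$-subsolution for both functions. Choose a smooth $\psi_1\ge\max\{\psi_0,\psi_2\}$ and $\delta>0$ such that $\ul u$ is a $\mathcal C$-subsolution for $e^\delta\psi_1$. Let $\psi_\tau$, $0\le\tau\le2$, be the piecewise linear path through $\psi_0,\psi_1,\psi_2$. By monotonicity, $a(\psi_\tau)\le0$.

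Whenever $b(\psi_\tau)\le\delta$, condition (C) holds for $\psi_\tau$. Then (B) holds, and so $b(\psi_\tau)=a(\psi_\tau)\le0$. Thus the continuous function $b(\psi_\tau)$ starts at $0$ and takes no value in $(0,\delta]$. Hence $b(\psi_2)\le0$, that is, $b\le a$. So (C) holds.
\end{proof}

In the boundary case of the hypothesis of \cite{Sun}, the limit solves the equation with its original constant.

\begin{corollary}
Let $\psi\equiv c$. Suppose that some $\ul u\in\cH$ satisfies $k\chi_{\ul u}^{k-1}\wedge\omega^{n-k}\ge lc\,\chi_{\ul u}^{l-1}\wedge\omega^{n-l}$. Then $b=0$ in Theorem \ref{main}, and $\p_tu\to0$ uniformly on $M$.
\end{corollary}

\begin{proof}
We have $a\le0$. If $a<0$, then (D) holds, so \eqref{elliptic} is solvable with $\beta=a$. Integration gives $\beta=0$, a contradiction. Hence $a=0$ and $\dot u\ge-o(1)$. Now $\int_M(e^{\dot u}-1)S_l(\chi_u)\,\omega^n=0$. The function $S_l(\chi_u)$ has constant integral and is bounded below by a positive constant. So $\dot u\to0$ in $L^1$. Theorem \ref{general} gives $b=0$, and therefore $\dot u\to0$ uniformly.
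\end{proof}

\end{document}
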